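\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathtools,enumerate}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Vt}{V^{\mathrm{tr}}}
\newcommand{\wick}[1]{{:}\,#1\,{:}}
\newcommand{\ev}[1]{\langle #1\rangle}

\begin{document}

\noindent{\LARGE\bf A non-perturbative construction of the $\phi^4$ quantum field on three-dimensional globally hyperbolic spacetimes\par}

\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
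\end{center}
{\small\noindent{\bf Abstract}

\noindent
We construct the $\phi^4$ quantum field, at arbitrary positive coupling and without ultraviolet cutoff, on every three-dimensional globally hyperbolic spacetime with compact Cauchy surfaces. The metric need not be stationary or analytic, and no Wick rotation is used. The main tool is a real-time flow equation in the cutoff, whose remainder is controlled by energy estimates. The limiting fields satisfy the canonical commutation relations and Einstein causality, and they are not generalised free fields. The relative $S$-matrices of external currents and local mass regulators also converge. This gives a non-perturbative meaning to the generating functional of the Lorentzian functional renormalization group for this model.\par}

\tableofcontents

\section{Introduction}

In this paper we prove that an interacting scalar quantum field exists on time-dependent curved spacetimes of dimension three. This is the lowest dimension in which normal ordering does not suffice to define the quartic interaction.

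On a generic globally hyperbolic spacetime, interacting fields are known as formal power series \cite{BF00,HW02}. In that framework D'Angelo, Drago, Pinamonti and Rejzner \cite{DDPR24} derived a Lorentzian Wetterich equation from the functional
\begin{equation}\label{eq:Z}
Z_k(j)=\big\langle S(V)^{-1}\star S(V+J+Q_k)\big\rangle ,
\end{equation}
where $V$ is the interaction, $J$ a source and $Q_k$ a local mass term. The first problem raised in their outlook is to give the relative $S$-matrix in \eqref{eq:Z} an exact meaning. Subsequent existence theorems for the flow concern the local potential approximation \cite{DP23,Cos26}. The dynamical $C^*$-algebras of \cite{BF20} contain such $S$-matrices as abstract generators, but they do not come with physically admissible states; see the review \cite{Rej26}.

Non-perturbative results are available mainly in two situations. In two dimensions, real-time methods apply to polynomial and sine-Gordon interactions \cite{Dim84,Sch05,BFR21}, and the $P(\phi)_2$ model exists on de Sitter space \cite{BJM23}. In three dimensions, the flat $\phi^4$ Hamiltonian was renormalized in \cite{Gli68} and shown to be bounded below in \cite{GJ73}. The Minkowski theory was then obtained from the Euclidean one \cite{FO76,MS76}, and the Euclidean measure has been constructed on compact Riemannian manifolds \cite{BDFT23}. A generic Lorentzian metric, however, has no Riemannian continuation. To our knowledge, the model has not been constructed on generic time-dependent backgrounds.

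The obstruction can be seen in the Hamiltonian $H(t)$. The usual existence theory for time-dependent Schr\"odinger equations requires a bound $\pm\dot H\le C(H-\inf H+1)$. With a cutoff $\kappa$, the basic stability estimate gives such a bound only with an additive error of order $\kappa$. Moreover, the interacting states leave the Fock space as $\kappa\to\infty$, in a way which depends on time.

Our observation is that uniform bounds are not needed. A state of energy about $\kappa$ has a field of amplitude about $\kappa^{1/2}$, the size of the free fluctuations. This information is enough to improve the bound on the excitation energy to $\kappa^{1-\gamma}$ for some $\gamma>0$. Between states obeying the improved bound we then obtain the flow equation
\begin{equation}\label{eq:flow-intro}
\kappa\partial_\kappa H=c_\kappa(t)-\frac{\mathrm{d}}{\mathrm{d}t}J+O(\kappa^{-1/100}).
\end{equation}
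Here $c_\kappa$ is a number, $J$ is an explicit operator with small matrix elements, and the derivative is taken in the Heisenberg picture. The number cancels on a closed time contour and the remainder is integrable in $\log\kappa$. Hence correlation functions converge, without passing to subsequences. The precise result is Theorem \ref{thm:main}.

Several ingredients come from earlier work. Dressing transformations go back to \cite{Gli68}, and flows of Hamiltonians are studied in \cite{GW93,LV26}. The splitting of the field into a Gaussian part and a regular shift, together with the estimates of Appendix \ref{app}, follows Barashkov and Gubinelli \cite{BG20}. We obtain the splitting from Talagrand's coupling \cite{Tal96}. Lemma \ref{lem:virial} is a hypervirial identity in the sense of \cite{Hir60}, and causality is proved by a Lieb--Robinson argument similar to \cite{NRSS09}.

The paper is organized as follows. Section \ref{sec:model} introduces the regularised theory and states the result. Section \ref{sec:apriori} contains the estimates at energy $\kappa$, and Section \ref{sec:energy} improves them. The flow equation is derived in Section \ref{sec:flow} and applied in Section \ref{sec:limit}. Section \ref{sec:outlook} lists what remains open.

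\section{The regularised theory}\label{sec:model}

\subsection{Classical field theory}

Let $(\mathcal M,g)$ be a smooth, three-dimensional, globally hyperbolic spacetime with a compact Cauchy surface $\Sigma$. By \cite{BS05} we can write $\mathcal M=\mathbb R\times\Sigma$ and $g=\Omega^2(-\mathrm{d}t^2+h_t)$. We consider the action
\[
I(\chi)=-\int\Big(\frac12\nabla_a\chi\nabla^a\chi+\frac{m_0^2}{2}\chi^2+\frac{\lambda_0}{4}\chi^4\Big)\dd\mathrm{vol}_g .
\]
Here $\lambda_0>0$ and $m_0^2$ are smooth real functions. The latter may have either sign and includes any coupling to the curvature.

Fix a smooth positive density $\mathrm{d}x$ on $\Sigma$, write $\mathrm{d}\mathrm{vol}_{h_t}=\varrho^2\mathrm{d}x$, and set $\phi=\Omega^{1/2}\varrho\chi$. With an external current $j$, the field equation becomes
\begin{equation}\label{eq:eom}
\ddot\phi+A(t)\phi+m^2\phi+\lambda\phi^3=j,\qquad A=1-\varrho\Delta_{h_t}\varrho^{-1},\qquad\lambda=\lambda_0\Omega\varrho^{-2},
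\end{equation}
for a smooth function $m^2$. The operator $A$ is self-adjoint on $L^2(\Sigma,\mathrm{d}x)$.

\subsection{The free field}

Let $\Psi^n$ denote the pseudodifferential operators on $\Sigma$ with symbols in $S^n_{1,0}$. There are real self-adjoint operators $\alpha(t)\in\Psi^0$ and $\omega(t)\in A^{1/2}+\Psi^0$, smooth in $t$ and with $\omega>0$, such that $s=\alpha+i\omega$ solves
\begin{equation}\label{eq:riccati}
\dot s+s^2+A=0 .
\end{equation}
Indeed, the symbolic construction of Hadamard states \cite{Jun96,GW14} gives such a family $s_0$ solving \eqref{eq:riccati} modulo smoothing operators. Fix $t_0$ and solve $\ddot u+Au=0$ with $u(t_0)=1$, $\dot u(t_0)=s_0(t_0)$. Then $\dot u-s_0u$ is smoothing, so $u$ is a smoothing perturbation of the invertible propagator of $s_0$. It is injective, because $\operatorname{Im}\ev{uf,\dot uf}>0$ is conserved. Thus $u$ is invertible and $s=\dot uu^{-1}$ is an exact solution.

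Let $\mu=\mu_t$ be the centred Gaussian measure with covariance $C=(2\omega)^{-1}$. Equation \eqref{eq:riccati} gives $\dot C=\alpha C+C\alpha$, so the linear flow $\dot\phi=\alpha\phi$ carries these measures into each other. We use this flow to identify all the spaces $L^2(\mu_t)$ with a single Fock space $\mathcal F$. A dot denotes the time derivative of a vector or an operator after this identification.

Let $\nabla=\delta/\delta\phi$, and put
\[
K=\tfrac12\nabla^*\nabla=\mathrm{d}\Gamma(\omega),\qquad\tilde\pi=-i(\nabla-\omega\phi),\qquad\pi=\tilde\pi+\alpha\phi .
\]
Then
\begin{equation}\label{eq:rules}
\dot\phi=\alpha\phi,\quad\dot\nabla=-\alpha\nabla,\quad\dot K=-\nabla^*\alpha\nabla,\quad i[K,\phi]=\tilde\pi,\quad i[K,\tilde\pi]=-\omega^2\phi .
\end{equation}
The operators $\phi,\pi$ are canonically conjugate. By \eqref{eq:riccati}, their Heisenberg evolution under $K(t)$ solves $\ddot\phi+A\phi=0$ with momentum $\pi$. When $K$ is applied to a function $P(\phi)$ which is then used as a multiplication operator, we write $LP$. The semigroup $e^{-uL}$ acts on Wick polynomials by $\phi\mapsto e^{-u\omega}\phi$.

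\subsection{The interacting field}

Choose a real, even Schwartz function $\rho$ with compactly supported Fourier transform and $\rho(z)=1+O(z^4)$. Set $\rho_M=\rho(A^{1/2}/M)$ and $\phi_M=\rho_M\phi$. By finite propagation speed, the kernel of $\rho_M$ is supported within distance $O(1/M)$ of the diagonal. The regularised interaction is
\begin{gather*}
V=V^{(4)}_\kappa+V^{(2)}-\int j\phi_\kappa\dd x,\qquad
V^{(4)}_M=\int\frac\lambda4\wick{\phi_M^4}\dd x,\qquad
V^{(2)}=\int\frac{m_\kappa^2}2\wick{\phi_\kappa^2}\dd x,\\
m_\kappa^2=m^2+\frac{3}{8\pi^2}(\lambda_0\Omega)^2\log\kappa .
\end{gather*}
Normal ordering refers to $\mu_t$. In the original variables the logarithm is the usual local mass counterterm $3\lambda_0^2\log\kappa/8\pi^2$.

We write $V=\int U(t,x,\phi_\kappa(x))\dd x$ with a polynomial $U$. To make the regularised dynamics elementary, we also cut off very large values of the field. Let $\vartheta$ be smooth, odd and non-decreasing, with $\vartheta(y)=y$ on $[-1,1]$ and $\vartheta'$ compactly supported. Define
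\[
R=\kappa^{2/3},\qquad\Vt=\int U\big(t,x,R\,\vartheta(\phi_\kappa(x)/R)\big)\dd x,\qquad H=K+\Vt .
\]
We shall see that the level $R$ is reached with a probability smaller than any power of $1/\kappa$.

Since $\Vt$ is bounded, $H(t)$ is self-adjoint on $D(K)$ and has compact resolvent. Its eigenvalues are denoted by $E_0\le E_1\le\dots$. The Dyson series defines the unitary propagator $\U_\kappa(t,t')$. It preserves $\bigcap_nD(K^n)=\bigcap_nD(H^n)$, and all computations below take place on this domain.

We take $j=0$ as the unperturbed theory and define, for real $f,g\in C^\infty(\Sigma)$,
\begin{align*}
\W_\kappa(t;f,g)&=\U_\kappa(t_0,t)\,e^{i(\phi(f)+\pi(g))}\,\U_\kappa(t,t_0),\\
H^{\mathrm{ren}}_\kappa(t)&=\U_\kappa(t_0,t)\,\big(H(t)-E_0(t)\big)\,\U_\kappa(t,t_0),\\
S_\kappa(q,j)&=\U_\kappa(t_0,t_+)\,\U^{q,j}_\kappa(t_+,t_-)\,\U_\kappa(t_-,t_0).
\end{align*}
In the last line $q,j$ are real, smooth and supported in $(t_-,t_+)\times\Sigma$, and $\U^{q,j}_\kappa$ is the propagator with current $j$ and mass term $m^2+q$.

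\begin{theorem}\label{thm:main}
There are a separable Hilbert space $\mathcal H$ and partial isometries $\T_\kappa:\mathcal H\to\mathcal F$, with $\T_\kappa^*\T_\kappa\to1$ strongly, such that the following hold.
\begin{enumerate}[(a)]
\item If $O_\kappa$ is $\W_\kappa(t;f,g)$, $e^{iuH_\kappa^{\mathrm{ren}}(t)}$ or $S_\kappa(q,j)$, then $\T_\kappa^*O_\kappa\T_\kappa$ converges strongly to a unitary as $\kappa\to\infty$. We call the limits $\W(t;f,g)$, $e^{iuH^{\mathrm{ren}}(t)}$ and $S(q,j)$. Finite products of the $O_\kappa$ and their inverses converge to the corresponding products.
\item $\W(t;f,g)$ is strongly continuous in $(t,f,g)$ and satisfies the Weyl relations at each $t$. The operator $H^{\mathrm{ren}}(t)$ is self-adjoint and non-negative, with compact resolvent.
\item $\W(t;f,g)$ and $\W(t';f',g')$ commute if $\{t\}\times\operatorname{supp}(f,g)$ and $\{t'\}\times\operatorname{supp}(f',g')$ are causally disjoint.
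\item The cubic term of \eqref{eq:eom} survives in the limit. Namely, strongly on $\mathcal H$,
\[
\lim_{b\to\infty}\W(t;0,bg)\,\W(t;0,-f)\,\W(t+b^{-3};0,f)\,\W(t;0,-bg)=\exp\Big(-i\int\lambda(t,x)g^3f\dd x\Big).
\]
\end{enumerate}
\end{theorem}

\begin{remark}
Statement (d) says that, after the field is shifted by $bg$, its momentum changes by $-\lambda g^3$ in the time $b^{-3}$. If the commutators of the fields were numbers, the phase would be additive in $g$. Hence the limit is not a generalised free field, and it determines $\lambda$.
\end{remark}

\begin{remark}
For a unit vector $\psi\in\mathcal H$ and a local regulator $q_k$, the expression $Z_k(j)=\ev{\psi,S(q_k,j)\psi}$ is a non-perturbative version of \eqref{eq:Z}.
\end{remark}

\subsection{Conventions}

Times range over a fixed compact interval and $\kappa$ is large. We write $X\lesssim Y$ if $X\le CY$ with $C$ independent of $\kappa$. We write $X\prec Y$, or $X=O_\prec(Y)$, if $|X|\le C_\delta\kappa^\delta Y$ for every $\delta>0$. If $X$ is a random variable, $X\prec Y$ means that this holds for each of its $L^p$ norms, $p<\infty$. A quantity is \textbf{negligible} if it is $O(\kappa^{-n})$ for all $n$. Vectors may depend on $\kappa$, and our constants depend on them only through the constants in the stated hypotheses.

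For $1\le M\le\kappa$ we write $T\in\Psi_M$ if $M^{-n}\partial_t^lT$ stays bounded in $\Psi^{-n}$ for all $n,l\ge0$. We use the following standard facts \cite[Chs.~II, XI, XII]{Tay81}.
\begin{itemize}
\item If $F$ ranges over a bounded set of symbols of order $n$, then $F(\omega)$ and $F(A^{1/2})$ are bounded in $\Psi^n$, together with their time derivatives. Their symbol is $F(|\xi|)$, modulo a bounded set of order $n-1$. In particular $\rho_M$ and $e^{-\omega/M}$ belong to $\Psi_M$.
\item $\Psi_M$ is stable under composition with $\Psi^0$ and with $\omega/M$. Its elements are uniformly bounded on the Sobolev spaces $W^{r,p}$, $1<p<\infty$.
\item For $T,\tilde T\in\Psi_M$, and with $d$ the distance between $x$ and $y$,
\begin{equation}\label{eq:kernels}
|T(x,y)|\lesssim(d+\tfrac1M)^{-2},\quad|(TC\tilde T)(x,y)|\lesssim(d+\tfrac1M)^{-1},\quad\|T\delta_x\|^2_{H^{-1}}\lesssim\log\kappa .
\end{equation}
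\end{itemize}

\section{A priori estimates}\label{sec:apriori}

\subsection{Stability}

For a unit vector $\psi$ we write $\ev O=\ev{\psi,O\psi}$. We denote by $\E$ the expectation under $|\psi|^2\mu$, and by $\E_\mu$ the Gaussian one.

\begin{lemma}\label{lem:coupling}
Under $|\psi|^2\mu$ one can write $\phi=\eta+\theta$, where $\eta$ has law $\mu$ and $\E\|\omega\theta\|_2^2\le2\ev K$.
\end{lemma}

\begin{proof}
Expand $\phi=\sum_n(2\omega_n)^{-1/2}\xi_ne_n$ in a real eigenbasis of $\omega$, so that $\ev K=\sum_n\omega_n\|\partial_{\xi_n}\psi\|^2$. Let $\xi_n^\circ$ be the image of $\xi_n$ under the increasing map which sends its conditional law, given $\xi_1,\dots,\xi_{n-1}$, to the standard Gaussian. The $\xi_n^\circ$ are independent standard Gaussians, and they define $\eta$.

In one dimension, the inequalities of Talagrand and Gross \cite{Tal96,Gro75} bound the quadratic cost of this map by the Fisher information relative to the Gaussian. By the Cauchy--Schwarz inequality, integrating out $\xi_{n+1},\xi_{n+2},\dots$ decreases the Fisher information in the variable $\xi_n$. Hence $\E|\xi_n-\xi_n^\circ|^2\le4\|\partial_{\xi_n}\psi\|^2$. Multiply by $\omega_n/2$ and sum.
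\end{proof}

\begin{proposition}\label{prop:stability}
Let $\tilde\theta$ be $\rho_\kappa\theta$ truncated pointwise at $\pm R/4$. There is $C_0$ such that $\Lambda:=H+C_0\kappa\log\kappa$ satisfies
\[
\ev\Lambda\gtrsim\ev K+\E\|\tilde\theta\|_4^4+\kappa\log\kappa .
\]
\end{proposition}

\begin{proof}
The Wick constant is $O(\kappa)$, so $y\,\partial_yU>0$ for $|y|\ge R/8$. Outside an event of negligible probability, $\|\rho_\kappa\eta\|_\infty\le R/8$. In that case the integrand of $\Vt$ is at least $U(\rho_\kappa\eta+\tilde\theta)$. Truncation does not increase the $H^1$ norm. Thus Lemmas \ref{lem:coupling} and \ref{lem:shift} give, with $\mathcal N=1+\ev K+\E\|\tilde\theta\|_4^4$,
\[
\ev H\ge c\,\mathcal N-C(\kappa\log\kappa)^{1/2}\mathcal N^{1/2}-C(\log\kappa)^C\mathcal N^{11/12}.
\]
The claim follows from Young's inequality.
\end{proof}

\subsection{Size of the field}

Let $\kappa\le E\le\kappa^{5/4}$. We say that $\psi$ has \textbf{energy $E$} if $\|\Lambda^n\psi\|\prec E^n$ for all $n\ge0$. A vector of energy $\kappa$ is called \textbf{tame}. We fix
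\[
\gamma=1/24 .
\]
A linear field $\Phi=\phi(f)+\pi(g)$ has \textbf{amplitude} $b$ if $f/b$ and $g/b$ stay bounded in $C^\infty(\Sigma)$. We always assume $1\le b\le\kappa^{(1-\gamma)/4}$.

\begin{lemma}\label{lem:moments}
Let $\psi$ be a unit vector of energy $E$, and let $T\in\Psi_\kappa$. There is an absolute constant $C_1$ such that:
\begin{enumerate}[(i)]
\item $\|T\phi\|_\infty\prec E^{1/2}$ under $|\psi|^2\mu$. Under the measure $\|\nabla\psi\|_2^2\,\mu$, every moment of $E^{-1/2}\|T\phi\|_\infty$ is $\prec\kappa^{C_1}$.
\item If $Y=\dot H$ or $Y=i[H,\Phi]$, then $\|(\operatorname{ad}_H^nY)\psi\|\prec\kappa^{C_1+n}$ for all $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
By a monomial of degree $n$ we mean a product of $n$ linear factors
\[
\ell=E^{-1/2}(T\phi)(x)\qquad\text{or}\qquad\ell=E^{-1/2}\kappa^{-1}(T\tilde\pi)(x),\qquad T\in\Psi_\kappa,
\]
and of finitely many factors $\beta(\phi_\kappa(x)/R)$, with $\beta$ bounded in $C_b^\infty$. A combination is an integral of monomials against a measure of mass $\prec1$.

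Splitting $\ell$ into creation and annihilation parts and using \eqref{eq:kernels}, we obtain for every vector $\chi$
\begin{equation}\label{eq:linear}
\|\ell\chi\|+\|\ell^*\chi\|\prec E^{-1/2}\|(K+\kappa)^{1/2}\chi\|\lesssim E^{-1/2}\|\Lambda^{1/2}\chi\| .
\end{equation}
The commutator of two factors is a combination of degree zero, so factors can be reordered modulo lower degree.

Next, $\Vt$ is $R^4$ times a combination of degree zero. By \eqref{eq:rules}, $[K,\ell]$ is $\kappa$ times a linear factor. The commutator $[\Vt,\ell]$ is $R^3/\kappa=\kappa$ times a combination of degree zero. Finally,
\[
[H,\beta(\phi_\kappa(x)/R)]=-iR^{-1}\beta'\,(\rho_\kappa\tilde\pi)(x)-\tfrac12R^{-2}\|\rho_\kappa\delta_x\|_2^2\,\beta'' .
\]
Since $E\le R^2$, it follows that $\kappa^{-1}\operatorname{ad}_H$ maps combinations to combinations, and raises the degree by at most one.

We claim that $\|P\psi\|\prec1$ for every combination $P$ and every vector $\psi$ of energy $E$. Assume this in degrees up to $n$, let $P$ have degree $n$, and put $X=\|\Lambda^{1/2}P\psi\|$. The vector $\Lambda\psi/E$ also has energy $E$. Moving one linear factor of $[H,P]$ to the left entry of the scalar product, we find
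\[
X^2=\ev{P\psi,P\Lambda\psi}+\ev{P\psi,[H,P]\psi}\prec E+\kappa E^{-1/2}X .
\]
Thus $X\prec E^{1/2}$, and \eqref{eq:linear} gives the claim in degree $n+1$.

The first part of (i) now follows from the Sobolev inequality $\|F\|_\infty\lesssim\kappa^{2/p}(\|F\|_p+\kappa^{-1}\|\omega F\|_p)$ with large $p$. For the second part, apply the identity
\[
\E_\mu\big[P\|\nabla\psi\|_2^2\big]=2\operatorname{Re}\ev{P\psi,K\psi}-\ev{LP}
\]
to even powers $P$ of $E^{-1/2}|(T\phi)(x)|$, and note that $\|K\psi\|\prec R^4$.

For (ii), the operators $\dot V^{\mathrm{tr}}$, $[H,\Phi]$ and $[\Vt,\nabla^*B\nabla]$, with $B\in\Psi^0$, are fixed powers of $\kappa$ times combinations. The remaining terms come from $\dot K$. They have the form $\nabla^*(\operatorname{ad}_\omega^n\alpha)\nabla$ with $\operatorname{ad}_\omega^n\alpha\in\Psi^0$, and these are $K$-bounded.
\end{proof}

Since $E^{1/2}\le\kappa^{-1/24}R$, on vectors of energy $E$ we can replace $\Vt$ and its derivatives by $V$ and its derivatives, at a negligible cost. We do so from now on. For the same reason, Proposition \ref{prop:stability} gives
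\begin{equation}\label{eq:Q}
\ev K+\Q\lesssim\ev\Lambda,\qquad\Q:=1+\E\|\rho_\kappa\theta\|_4^4 .
\end{equation}
For $T\in\Psi_M$ we have $\|T\eta\|_\infty\prec M^{1/2}$, and therefore $\|T\theta\|_\infty\prec E^{1/2}$. Moreover $\|(1-\rho_M)\theta\|_2\lesssim M^{-1}\|\theta\|_{H^1}$. Interpolating between $L^2$ and $L^\infty$, we get
\begin{equation}\label{eq:L4}
\E\|T\theta\|_4^4\lesssim\E\|\rho_M\theta\|_4^4+O_\prec(E^2/M^2),\qquad T\in\Psi_\kappa,\quad M\le\kappa .
\end{equation}
The time derivative of $T\phi$ is $(\dot T+T\alpha)\phi$. Hence Lemma \ref{lem:shift} and \eqref{eq:L4} yield
\begin{align}
|\ev{\dot V^{(4)}_M}|&\lesssim\Q+O_\prec\big((ME)^{1/2}+E^{11/12}\big),\label{eq:Vdot}\\
|\ev{[H,\Phi]}|&\lesssim b\,\Q^{3/4}+O_\prec(bE^{2/3}).\label{eq:Weyl}
\end{align}
The quadratic and linear parts of $V$, and their derivatives in $t$ and $\log\kappa$, have expectations $O_\prec(E^{1/2})$. It is important that the coefficients of $\Q$ in \eqref{eq:Vdot} and \eqref{eq:Weyl} carry no factor $\kappa^\delta$.

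\subsection{Propagation of tame vectors}

\begin{proposition}\label{prop:tame}
The propagator $\U_\kappa(t,t')$ and the operators $e^{i\Phi}$ map tame unit vectors to tame vectors.
\end{proposition}

\begin{proof}
Fix a small $\delta>0$. Let $\zeta$ be smooth and non-increasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $\kappa^{1+\delta}\le E\le\kappa^{1+2\delta}$, the derivative of $\ev{\zeta(\Lambda/E)}$ along either evolution is the expectation of $\mathcal D[Y]$. Here $Y$ is as in Lemma \ref{lem:moments}, and $\mathcal D$ is the derivative of the map $\Lambda\mapsto\zeta(\Lambda/E)$.

In an eigenbasis of $\Lambda$, the map $\mathcal D$ multiplies matrix elements by divided differences of $\zeta(\cdot/E)$. Extending $\zeta$ to a test function and using its Fourier transform shows that $\mathcal D$ has norm $\lesssim1/E$ on bounded operators.

Let $\Pi$ be the spectral projection of $\Lambda$ on $[E/2,4E]$. By \eqref{eq:rules}, \eqref{eq:Q}, \eqref{eq:Vdot} and \eqref{eq:Weyl}, we have $\|\Pi Y\Pi\|\lesssim E$. Every other block of $\mathcal D[Y]$ either vanishes or comes from a block of $Y$ between two spectral intervals at distance at least $E/2$, one of which lies below $4E$. On such a block $\operatorname{ad}_H$ has an inverse of norm at most $2/E$. By Lemma \ref{lem:moments}(ii), the block is $\prec\kappa^{C_1}(\kappa/E)^n$ for every $n$, and hence negligible.

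Consequently the functions $y_n=1-\ev{\zeta(4^{-n}\kappa^{-1-\delta}\Lambda)}$ satisfy
\[
|\dot y_n|\le Cy_{n-1}+\text{negligible terms},\qquad1<4^n\le\kappa^\delta .
\]
They are initially negligible, and $y_0\le1$. Thus $y_n\le C^n/n!$ up to negligible terms. The largest allowed $n$ is proportional to $\log\kappa$. So the spectral weight of $\Lambda$ above $2\kappa^{1+2\delta}$ stays negligible.

By interpolation, it remains to bound each $\|\Lambda^n\psi\|$ by some power of $\kappa$. It is equivalent to bound $\|K^n\psi\|$ in this way. For $e^{i\Phi}$ this is immediate. For the propagator, $\operatorname{ad}_K^l\Vt$ is bounded relative to $K^{l/2}$ with constants polynomial in $\kappa$. Therefore
\[
\frac{\mathrm{d}}{\mathrm{d}t}\|(K+1)^n\psi\|\lesssim\|(K+1)^n\psi\|+\kappa^{C_n}\|(K+1)^n\psi\|^{1-\frac1{2n}},
\]
which gives the required bound.
\end{proof}

\section{The renormalized energy}\label{sec:energy}

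\subsection{Self-averaging of polynomial functionals}

For $n=4,6$, let $\PP^n_M$ consist of the integrals, against measures of mass $\prec1$, of functionals
\[
\int\wick{\textstyle\prod_{i=1}^n(T_i\phi)(x_i)}\ \nu(\mathrm{d}x_1\cdots\mathrm{d}x_n),\qquad T_i\in\Psi_M,
\]
where each marginal of $|\nu|$ is at most $\mathrm{d}x$. Define $\PP^2_M$ in the same way from $\wick{\ev{T_1\phi,BT_2\phi}}$, with $B$ bounded on $L^2(\Sigma)$. We put
\[
\PP_M=M\PP_M^2+\PP_M^4+\kappa^{-1}\PP_M^6,\qquad\epsilon_M=M^{-3/2}\big(M\kappa^{1/4}+(\kappa\Q)^{1/2}\big).
\]
In a tame state $\Q\prec\kappa$, so $\epsilon_M\prec\kappa^{1/4}M^{-1/2}$ whenever $M\ge\kappa^{3/4}$.

\begin{lemma}\label{lem:LLN}
Let $\psi$ be a tame unit vector, $P\in\PP_M$, $\tilde P\in\PP_{\tilde M}$, and let $B$ be bounded on $L^2(\Sigma)$. Measuring Hessians in the operator norm of $L^2(\Sigma)$, we have
\begin{gather}
\|\nabla P(\eta)\|_2\prec M^{3/2},\qquad\|\nabla^2P(\eta)\|\prec M,\qquad\|\nabla^2P(\phi)\|\prec\kappa,\label{eq:P1}\\
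\E\|\nabla P(\phi)-\nabla P(\eta)\|_2^2\prec M^3\epsilon_M^2,\qquad\E|P(\phi)|\prec M^2+\Q,\label{eq:P2}\\
\E\big|\nabla P\cdot B\nabla\tilde P-\E_\mu[\nabla P\cdot B\nabla\tilde P]\big|\prec(M\tilde M)^{3/2}(\epsilon_M+\epsilon_{\tilde M}+\epsilon_M\epsilon_{\tilde M}).\label{eq:P3}
\end{gather}
For $P\in\PP^4_M$, the first bound also holds in $L^4(\Sigma)$.
\end{lemma}

\begin{proof}
Consider a quartic term. A Wick monomial is bounded by a constant times $\prod_i(M^{1/2}+|T_i\phi(x_i)|)$. Because of the condition on the marginals, H\"older's inequality reduces every estimate to $L^p(\Sigma)$ norms of the factors. Supremum norms give \eqref{eq:P1}. The $L^4$ norms and \eqref{eq:L4} give the second bound in \eqref{eq:P2}.

The terms of $\nabla P(\eta+\theta)-\nabla P(\eta)$ with one factor $\theta$ have $L^2$ norm at most $O_\prec(M)\|T\theta\|_2$. Those with two or three such factors have norm at most $O_\prec(\kappa^{1/2})\|T\theta\|_4\|\tilde T\theta\|_4$. This gives the first bound in \eqref{eq:P2}. In a sextic term the two additional factors are each $\prec\kappa^{1/2}$. Quadratic terms are estimated directly in $L^2$.

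For \eqref{eq:P3}, first replace $\phi$ by $\eta$ using \eqref{eq:P2}. By the Gaussian Poincar\'e inequality $\operatorname{Var}_\mu F\lesssim\E_\mu\|\nabla F\|_2^2$ and \eqref{eq:P1}, the remaining fluctuation is $\prec M\tilde M^{3/2}+\tilde MM^{3/2}$. This is within the stated bound.
\end{proof}

By Lemma \ref{lem:moments}(i), the bound on $\nabla^2P(\phi)$ may also be used between $\nabla\psi$ and $\nabla\psi$, with a negligible error.

Put $F_M=M\partial_MV_M^{(4)}=\int\lambda\wick{\phi_M^3\,(M\partial_M\rho_M)\phi}\dd x$. Since $\rho(z)=1+O(z^4)$, the operator in the last factor lies in $\Psi_M(\omega/M)^4$. For $r\ge2$,
\[
\Psi_M(\omega/M)^re^{-u\omega}\subset(1+uM)^{-2}\,\Psi_M(\omega/M)^{r-2},
\]
and time derivatives preserve these classes. The formula $L^{-1}=\int_0^\infty e^{-uL}\dd u$ therefore gives
\begin{equation}\label{eq:classes}
L^{-1}F_M\in M^{-1}\PP^4_M,\qquad L^{-2}F_M,\ \ L^{-1}\partial_t(L^{-1}F_M)\in M^{-2}\PP_M^4 .
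\end{equation}
The same holds for their time derivatives.

\subsection{A hypervirial identity}

For a real polynomial $G(\phi)$, set $J_G=i[K,G]$. Explicitly,
\begin{equation}\label{eq:current}
\ev{\chi_1,J_G\chi_2}=\tfrac i2\,\E_\mu\big[\nabla G\cdot(\chi_2\,\overline{\nabla\chi_1}-\overline{\chi_1}\,\nabla\chi_2)\big].
\end{equation}
By \eqref{eq:rules}, $\dot J_G$ is given by the same expression with $\nabla G$ replaced by $\nabla\dot G-2\alpha\nabla G$.

\begin{lemma}\label{lem:virial}
$i[H,J_G]=-L^2G+\nabla^*(\nabla^2G)\nabla-\nabla G\cdot\nabla\Vt$.
\end{lemma}

\begin{proof}
Since $[K,G]=LG-\nabla G\cdot\nabla$, the potential contributes the last term. Write the multiplication operator $G$ in normal order. Consider a term which creates the energy $a_+$ and annihilates the energy $a_-$. It is multiplied by $(a_+-a_-)^2$ in $[K,[K,G]]$, by $(a_++a_-)^2$ in $L^2G$, and by $4a_+a_-$ in $\nabla^*(\nabla^2G)\nabla$.
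\end{proof}

\subsection{The improved estimate}

We now remove the leading effect of the modes above an intermediate scale $N$. Define
\[
N=\kappa^{5/6},\qquad W=L^{-1}(V^{(4)}_\kappa-V_N^{(4)}),\qquad D=\nabla+\nabla W,\qquad e=\E_\mu[W\,LW].
\]
Since $W=\int_N^\kappa L^{-1}F_M\dd M/M$, Lemma \ref{lem:LLN} gives, in tame states,
\begin{equation}\label{eq:W}
\|\nabla W(\eta)\|_4\prec\kappa^{1/2},\qquad\|\nabla^2W(\eta)\|\prec1,\qquad\E\|\nabla W(\phi)-\nabla W(\eta)\|_2^2\prec\kappa^{1/2}.
\end{equation}
Moreover, $\nabla W\cdot B\nabla W$ differs from its Gaussian mean by $O_\prec(\kappa^{3/4})$ in $L^1$.

\begin{proposition}\label{prop:energy}
Let $\psi$ be a tame unit vector, and let $\mathcal E=\ev{H-E_0}$.
\begin{enumerate}[(i)]
\item $\|D\psi\|^2+\Q\lesssim\mathcal E+O_\prec(\kappa^{11/12})$.
\item Along the time evolution, $\mathcal E(t)\lesssim\mathcal E(t')+O_\prec(\kappa^{11/12})$.
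\item After applying $e^{i\Phi}$, the new value of $\mathcal E$ is $\lesssim\mathcal E+b^4+O_\prec(\kappa^{11/12})$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Integration by parts gives $\frac12\|D\psi\|^2=\ev{K+LW+\frac12\|\nabla W\|_2^2}$. The Gaussian mean of the last term is $e$. Applying Lemma \ref{lem:shift} to $V_N^{(4)}$, we get
\begin{equation}\label{eq:square}
\ev H+e=\tfrac12\|D\psi\|^2+\E\int\frac\lambda4(\rho_N\theta)^4\dd x+O_\prec(\kappa^{11/12}).
\end{equation}
In view of \eqref{eq:L4}, it remains to prove
\begin{equation}\label{eq:E0}
E_0=-e+O_\prec(\kappa^{11/12}).
\end{equation}
Testing $H$ on the constant function shows that $E_0\le1$, so a ground state is tame. Apply Lemma \ref{lem:virial} to it, with $G=L^{-2}F_\kappa$. The commutator has zero expectation and the Hessian term is $\prec1$. The Hellmann--Feynman formula and \eqref{eq:P3} give
\[
\kappa\partial_\kappa E_0=-\E_\mu[\nabla G\cdot\nabla V_\kappa^{(4)}]+O_\prec(\kappa^{3/4})=-\kappa\partial_\kappa\|L^{-1/2}V_\kappa^{(4)}\|^2+O_\prec(\kappa^{3/4}).
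\]
We integrate this in $\kappa$. By \eqref{eq:P1} and \eqref{eq:classes}, $\|L^{-1/2}F_M\|^2=\frac12\E_\mu\|\nabla L^{-1}F_M\|_2^2\prec M$. Thus $\|L^{-1/2}V_M^{(4)}\|\prec M^{1/2}$. It follows that $e$ and $\|L^{-1/2}V_\kappa^{(4)}\|^2$ differ by $O_\prec((N\kappa)^{1/2})$, which proves \eqref{eq:E0}.

(ii) The vector stays tame by Proposition \ref{prop:tame}. We have $\dot K=-\nabla^*\alpha\nabla$ and $\partial_t(LW)=L\dot W-\nabla^*(\alpha\nabla W)$. Therefore
\[
\ev{\dot H}=-\ev{D\psi,\alpha D\psi}+\ev{\dot V_N^{(4)}}+\ev{L\dot W}+\ev{\nabla W\cdot\alpha\nabla W}+O_\prec(\kappa^{1/2}).
\]
To treat $L\dot W$ we apply Lemma \ref{lem:virial} with $\tilde G=L^{-1}\dot W$. By \eqref{eq:classes} and Lemma \ref{lem:LLN}, the expectations of $J_{\tilde G}$ and $\dot J_{\tilde G}$ are $\prec(\kappa/N)^{1/2}$. The Hessian term is $\prec\kappa^2/N^2$. The product $\nabla\tilde G\cdot\nabla V$ differs from its Gaussian mean by $O_\prec(\kappa^{7/4}/N)$, and $V_N^{(4)}$ contributes $O_\prec(N)$ to that mean. Hence
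\[
\ev{L\dot W}=-\frac{\mathrm{d}}{\mathrm{d}t}\ev{J_{\tilde G}}-2\E_\mu[\dot W\,LW]+O_\prec(\kappa^{11/12}).
\]
On the other hand, $\dot e=2\E_\mu[\dot W\,LW]-\E_\mu[\nabla W\cdot\alpha\nabla W]$. The terms of order $\kappa$ therefore cancel, and
\[
\frac{\mathrm{d}}{\mathrm{d}t}\ev{H+e+J_{\tilde G}}=-\ev{D\psi,\alpha D\psi}+\ev{\dot V_N^{(4)}}+O_\prec(\kappa^{11/12}).
\]
By \eqref{eq:Vdot} and (i), the right-hand side has modulus $\lesssim\mathcal E+O_\prec(\kappa^{11/12})$. We conclude by \eqref{eq:E0} and Gr\"onwall's lemma.

(iii) Along $e^{ir\Phi}\psi$, the bound \eqref{eq:Weyl} gives $|\partial_r\mathcal E|\lesssim\Q+b^4+O_\prec(\kappa^{11/12})$. We use (i) and Gr\"onwall's lemma again.
\end{proof}

We call a tame vector of bounded norm \textbf{good} if $\ev{\psi,(H-E_0)\psi}\prec\kappa^{1-\gamma}$. Good vectors form a vector space containing the ground states. By adding a large fixed multiple of a ground state, we see that each of them is a bounded linear combination of two good unit vectors. They are preserved by the propagators, by $e^{i\Phi}$, and by bounded functions of $H$.

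\section{Flow equation}\label{sec:flow}

From now on a prime on an operator or a functional denotes $\kappa\partial_\kappa$. We set
\[
G=L^{-2}F_\kappa=\int_0^\infty v\dd v\int\lambda\,\wick{(\rho_\kappa e^{-v\omega}\phi)^3\,(\rho_\kappa'e^{-v\omega}\phi)}\dd x,\qquad J=J_G .
\]

\subsection{Mass renormalization}

Lemma \ref{lem:virial} trades $F_\kappa$ for $-\nabla G\cdot\nabla V$. The next lemma shows that the relevant part of this product is cancelled by the counterterm.

\begin{lemma}\label{lem:mass}
Let $F^{(2)}=(V^{(2)})'-\nabla G\cdot\nabla V_\kappa^{(4)}+\E_\mu[\nabla G\cdot\nabla V_\kappa^{(4)}]$. For $0\le u\le1$,
\[
e^{-uL}F^{(2)}\in\kappa^{-1}\PP_{M(u)},\qquad M(u)=\min(\kappa,1/u).
\]
\end{lemma}

\begin{proof}
The product $\nabla G\cdot\nabla V_\kappa^{(4)}$ is $\kappa^{-2}$ times an average of products of two cubic Wick monomials. These sit at points $x$ and $y$, joined by a kernel in $\Psi_\kappa$. We expand by Wick's theorem. By \eqref{eq:kernels}, a term with $n$ contractions has weight $\lesssim\kappa^{-2}(d+1/\kappa)^{-2-n}$.

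The terms $n=0$ and $n=1$ thus belong to $\kappa^{-2}\PP^6_\kappa$ and $\kappa^{-1}\PP_\kappa^4$. Since $\Psi_\kappa e^{-u\omega}\subset\Psi_{M(u)}$, they satisfy the claim. The term $n=3$ is the constant which has been subtracted.

It remains to study the quadratic part. We call \emph{irrelevant} any average, of mass $\prec1$, of terms $\kappa^{-1}\wick{\ev{T_1\phi,BT_2\omega\phi}}$ with $T_i\in\Psi_\kappa$ and $B$ bounded. Irrelevant terms satisfy the claim. We have
\begin{equation}\label{eq:high}
\rho_\kappa'e^{-v\omega}\in(1+v\kappa)^{-4}\Psi_\kappa,\qquad\rho_\kappa'e^{-v\omega}\in\kappa^{-1}(1+v\kappa)^{-3}\Psi_\kappa\,\omega .
\end{equation}
Hence every quadratic term in which $\rho'_\kappa$ acts on an uncontracted field is irrelevant. In particular, modulo irrelevant terms,
\begin{equation}\label{eq:counter}
(V^{(2)})'=\frac3{16\pi^2}\int(\lambda_0\Omega)^2\wick{\phi_\kappa^2}\dd x .
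\end{equation}

Let $C_v$ and $\hat C_v$ be the kernels of $\rho_\kappa e^{-v\omega}C\rho_\kappa$ and $\rho_\kappa'e^{-v\omega}C\rho_\kappa$. The kernels joining the two vertices are $-2\partial_vC_v$ and $-2\partial_v\hat C_v$. Counting contractions, the other quadratic terms of $\nabla G\cdot\nabla V^{(4)}_\kappa$ add up to
\[
-36\int_0^\infty v\dd v\iint\lambda(x)\lambda(y)\,\partial_v(C_v^2\hat C_v)(x,y)\,\wick{(\rho_\kappa e^{-v\omega}\phi)(x)\,\phi_\kappa(y)}\dd x\dd y .
\]
By \eqref{eq:high}, the weight is $\lesssim v(1+v\kappa)^{-4}(d+1/\kappa)^{-4}$. Its integral against $v+d$, in the variables $v$ and $y$, is $O(1/\kappa)$. We may therefore drop $e^{-v\omega}$ from the first field, using $1-e^{-v\omega}=\int_0^ve^{-w\omega}\omega\dd w$. We may also replace $\phi_\kappa(y)$ by $\phi_\kappa(x)$, since the resulting difference operator has norm $O(1/\kappa)$ from $H^1$ to $L^2$. Both errors are irrelevant. After an integration by parts in $v$ we are left with $\int\sigma\wick{\phi_\kappa^2}\dd x$, where
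\[
\sigma(x)=36\,\lambda(x)\int_0^\infty\!\!\int\lambda(y)\,(C_v^2\hat C_v)(x,y)\dd y\dd v .
\]

Put $r=v+d+1/\kappa$. Then $|C_v|\lesssim r^{-1}$ and $|\hat C_v|\lesssim\kappa^{-1}r^{-2}$, so the region $r\gtrsim1$ contributes $O(1/\kappa)$. In the remaining region we freeze $\lambda$, $\varrho$ and $h_t$ at $x$, and we replace the kernels by those of their principal symbols. The errors in the kernels come from an operator of order $-2$, and from $\kappa^{-1}$ times an operator of order $-1$. They are $O(1+|\log d|)$ and $O(\kappa^{-1}d^{-1})$ respectively. Altogether $\sigma$ changes by $O_\prec(1/\kappa)$.

In normal coordinates, and relative to the Riemannian volume, the frozen kernel $C_v$ is the Fourier transform of $\rho(|\xi|/\kappa)^2e^{-v|\xi|}/2|\xi|$. It has the form $\kappa c(\kappa X)$ with $X=(v,y)$, and $c(X)\sim(4\pi|X|)^{-1}$ at infinity. Moreover $\hat C_v=\frac12\kappa\partial_\kappa C_v$. The frozen integral is thus
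\[
6(\lambda_0\Omega)^2\int_{v>0}\operatorname{div}(Xc^3)\dd^3X=6(\lambda_0\Omega)^2\frac{2\pi}{(4\pi)^3}=\frac{3(\lambda_0\Omega)^2}{16\pi^2}.
\]
This cancels \eqref{eq:counter}, and the error $O_\prec(1/\kappa)$ in $\sigma$ is irrelevant.
\end{proof}

\subsection{The equation and its remainder}

\begin{theorem}\label{thm:flow}
There is a real number $c_\kappa(t)$, independent of $m^2$ and $j$, such that for good vectors $\chi_1,\chi_2$
\begin{gather}
\big|\ev{\chi_1,(H'+i[H,J]-c_\kappa)\chi_2}\big|\prec\kappa^{-\gamma/4},\label{eq:flow}\\
|\ev{\chi_1,J\chi_2}|+|\ev{\chi_1,\dot J\chi_2}|\prec\kappa^{-\gamma/2}.\label{eq:Jsmall}
\end{gather}
\end{theorem}

\begin{proof}
We may take unit vectors. By Proposition \ref{prop:energy}, both satisfy $\|D\chi\|^2+\Q\prec\kappa^{1-\gamma}$. For a multiplication operator $P$ we use
\[
|\ev{\chi_1,P\chi_2}|^2\le\ev{\chi_1,|P|\chi_1}\ev{\chi_2,|P|\chi_2}.
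\]

Since $W$ is real, \eqref{eq:current} is unchanged if $\nabla\chi_i$ is replaced by $D\chi_i$. The mean square norms of $\nabla G$ and $\nabla\dot G$ are $\prec\kappa^{-1}$. This proves \eqref{eq:Jsmall}.

By Lemma \ref{lem:virial}, and up to the negligible effect of the truncation,
\begin{equation}\label{eq:decomp}
H'+i[H,J]=-\E_\mu[\nabla G\cdot\nabla V^{(4)}_\kappa]+\nabla^*(\nabla^2G)\nabla+F^{(2)}-\nabla G\cdot\nabla V^{(2)}+\nabla G\cdot\rho_\kappa j-\phi(\rho_\kappa'j).
\end{equation}
The last two terms are $\prec\kappa^{-1/2}$. The term $\nabla G\cdot\nabla V^{(2)}$ has Gaussian mean zero. Since $V^{(2)}\in\kappa^{-1}\PP_\kappa$, it is $\prec\kappa^{-1/4}$ in $L^1$ by \eqref{eq:P3}.

\emph{The Hessian term.} We insert $\nabla=D-\nabla W$ and use $\|\nabla^2G\|\prec\kappa^{-1}$. By \eqref{eq:W}, the terms containing $D$ are $\prec\kappa^{-\gamma/2}$. What remains is the function $P=\nabla W\cdot(\nabla^2G)\nabla W$.

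Replacing $\nabla W(\phi)$ by $\nabla W(\eta)$ changes $P$ by $O_\prec(\kappa^{-1/4})$ in $L^1$. Replacing next $\nabla^2G(\phi)$ by $\nabla^2G(\eta)$ changes it by an average of terms bounded by
\[
O_\prec(\kappa^{-3/2})\,\|T\theta\|_2\,\|\nabla W(\eta)\|_4^2 .
\]
Their expectation is again $\prec\kappa^{-1/4}$. Finally, \eqref{eq:P1}, \eqref{eq:W} and the same H\"older estimate give $\|\nabla P(\eta)\|_2\prec\kappa^{-1/2}$. By the Poincar\'e inequality, $P=\E_\mu P+O_\prec(\kappa^{-1/4})$ in $L^1$.

\emph{The term $F^{(2)}$.} Let $\tau=\kappa^{-1/2+\gamma/4}$, and write
\[
F^{(2)}=e^{-\tau L}F^{(2)}+LG_2,\qquad G_2=\int_0^\tau e^{-uL}F^{(2)}\dd u .
\]
By Lemma \ref{lem:mass} and \eqref{eq:P2}, the first summand has $L^1$ norm $\prec\kappa^{-1}(\tau^{-2}+\Q)\prec\kappa^{-\gamma/2}$. For the second, integration by parts gives
\begin{equation}\label{eq:G2}
\ev{\chi_1,(LG_2)\chi_2}=\tfrac12\E_\mu\big[\nabla G_2\cdot(\chi_2\overline{D\chi_1}+\overline{\chi_1}D\chi_2)\big]-\ev{\chi_1,(\nabla G_2\cdot\nabla W)\chi_2}.
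\end{equation}
We have
\[
\frac1\kappa\int_0^\tau M(u)^{3/2}\dd u\lesssim\kappa^{-1/2},\qquad
\frac1\kappa\int_0^\tau M(u)^{3/2}\epsilon_{M(u)}\dd u\prec\kappa^{-3/4}+\tau\Big(\frac\Q\kappa\Big)^{1/2}\prec\kappa^{-1/2-\gamma/4}.
\]
Lemma \ref{lem:LLN} now shows that $\E\|\nabla G_2\|_2^2\prec\kappa^{-1}$. Thus the first term in \eqref{eq:G2} is $\prec\kappa^{-\gamma/2}$. The same lemma shows that $\nabla G_2\cdot\nabla W$ equals its Gaussian mean up to $O_\prec(\kappa^{-\gamma/4})$ in $L^1$.

We have proved \eqref{eq:flow} with
\[
c_\kappa=\E_\mu\big[-\nabla G\cdot\nabla V_\kappa^{(4)}+\nabla W\cdot(\nabla^2G)\nabla W-\nabla G_2\cdot\nabla W\big].
\]
Only the quartic part of $G_2$ contributes to the last term. Hence $c_\kappa$ does not depend on $m^2$ or $j$.
\end{proof}

\section{Applications of the flow equation}\label{sec:limit}

We now prove Theorem \ref{thm:main}. Since $\gamma/4=1/96$, the errors in Theorem \ref{thm:flow} are $O(\kappa^{-1/100})$.

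\subsection{Removal of the cutoff}

\emph{The spectrum.} Fix $t$. Each $E_n$ is locally Lipschitz in $\kappa$. Almost everywhere, $\kappa\partial_\kappa E_n$ is the expectation of $H'$ in a corresponding unit eigenvector. If $E_n-E_0\le\kappa^{1-\gamma}$, that eigenvector is good, and so
\begin{equation}\label{eq:eigen}
\kappa\partial_\kappa E_n=c_\kappa+O(\kappa^{-1/100}),
\end{equation}
uniformly in $n$. Thus a gap $E_n-E_0$ which lies below $\kappa^{1-\gamma}$ for one sufficiently large $\kappa$ stays below this threshold and converges. Any other gap tends to infinity.

Given $E$, choose $\kappa_0$ with $\kappa_0^{1-\gamma}>E+2$, and so large that the integrated error beyond $\kappa_0$ changes a gap by less than $1$. Only finitely many gaps are at most $E+2$ at $\kappa_0$, and the others remain above $E+1$. Hence the limiting gaps have finite multiplicities and no finite accumulation point.

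\emph{The Hilbert space.} Take $t=t_0$. For each limiting gap, let $\Pi_\kappa$ be the spectral projection of $H$ on the eigenvalues whose gaps converge to it. For large $\kappa$ this cluster is uniformly isolated. The equation $\psi_\kappa'=\Pi_\kappa'\psi_\kappa$ identifies the ranges of the $\Pi_\kappa$ unitarily. Let $\mathcal H$ be the direct sum of the resulting finite-dimensional spaces. We define $\T_\kappa\psi=\psi_\kappa$ on a number of summands which increases slowly with $\kappa$, and $\T_\kappa=0$ on the others.

Let $\psi_n$ be a unit eigenvector in a cluster, and let $\chi$ be good. Then $\tilde\chi=(H-E_n)^{-1}(1-\Pi_\kappa)\chi$ is good and orthogonal to $\psi_n$. Theorem \ref{thm:flow} gives
\begin{equation}\label{eq:transport}
\ev{\chi,\Pi_\kappa'\psi_n}=-\ev{\tilde\chi,H'\psi_n}=i\ev{(1-\Pi_\kappa)\chi,J\psi_n}+O(\kappa^{-1/100})=O(\kappa^{-1/100}).
\end{equation}

\emph{Convergence of matrix elements.} Let $O_\kappa$ be a finite product of the operators in Theorem \ref{thm:main}(a) and their inverses. It consists of propagators along a closed time contour, with insertions of $e^{i\Phi}$ and $e^{iu(H-E_0)}$. Take $\psi,\tilde\psi$ in a finite sum of clusters, and differentiate
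\[
z_\kappa=\ev{\tilde\psi_\kappa,O_\kappa\psi_\kappa}
\]
with respect to $\log\kappa$. At each point of the contour, the vectors $\chi_1,\chi_2$ obtained by propagating from the two ends are good, and $\ev{\chi_1,\chi_2}=z_\kappa$.

The derivatives of $\psi_\kappa$ and $\tilde\psi_\kappa$ contribute $O(\kappa^{-1/100})$ by \eqref{eq:transport}. The operators $e^{i\Phi}$ do not depend on $\kappa$. By Duhamel's formula and Theorem \ref{thm:flow}, a propagator contributes
\[
-i\int\ev{\chi_1,H'\chi_2}\dd t=-iz_\kappa\int c_\kappa\dd t+i\int\frac{\mathrm{d}}{\mathrm{d}t}\ev{\chi_1,J\chi_2}\dd t+O(\kappa^{-1/100}).
\]
The boundary terms are bounded by \eqref{eq:Jsmall}. The integrals of $c_\kappa$ add up to zero, because the contour is closed and $c_\kappa$ does not depend on $q$ or $j$. An insertion $e^{iu(H-E_0)}$ is treated in the same way, and there $c_\kappa$ cancels by \eqref{eq:eigen}. We conclude that $z_\kappa$ converges, with
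\begin{equation}\label{eq:rate}
|z_\kappa-z_\infty|\lesssim\kappa^{-1/100}.
\end{equation}
The bound is uniform for bounded times and bounded $u$. It is also uniform over Weyl operators of amplitude $b\le\kappa^{(1-\gamma)/4}$.

\emph{Unitarity.} Apply \eqref{eq:rate} to $O_\kappa^*e^{iuH_\kappa^{\mathrm{ren}}(t_0)}O_\kappa$. It shows that the characteristic function of $H^{\mathrm{ren}}_\kappa(t_0)$ in the vector $O_\kappa\psi_\kappa$ converges uniformly on $|u|\le1$. The limit is continuous, so the spectral measures are tight. Therefore $O_\kappa\psi_\kappa$ lies in a fixed finite sum of clusters, up to an arbitrarily small error.

It follows that $\T_\kappa^*O_\kappa\T_\kappa$ converges strongly to an isometry, and that limits of products are products of limits. The same applies to $O_\kappa^*$, so the limit is unitary. This proves (a).

The Weyl relations and the group law in $u$ pass to the limit. Continuity follows from the uniformity of \eqref{eq:rate}. The generator $H^{\mathrm{ren}}(t)$ is non-negative. Its spectral projections on bounded intervals have finite rank, since those of $H_\kappa^{\mathrm{ren}}(t)$ have bounded rank. This proves (b).

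\subsection{Einstein causality}

Assume $t\ge t'$ and put $O=\W_\kappa(t';f',g')$. Write $\Vt=\int U^{\mathrm{tr}}(\phi_\kappa)\dd x$, and let $\Delta(t,t_1)$ be the retarded propagator of $\partial_t^2+A$. The Heisenberg field satisfies
\begin{equation}\label{eq:YF}
\phi^H(t)=\phi^{\mathrm{free}}(t)-\int_{t'}^t\Delta(t,t_1)\,\rho_\kappa\,(\partial_yU^{\mathrm{tr}})(\phi^H_\kappa(t_1))\dd t_1 ,
\end{equation}
where $\phi^{\mathrm{free}}$ is the free solution with the same data at $t'$. The function $\partial_yU^{\mathrm{tr}}$ has the form $R^3\beta(y/R)$, with $\beta$ bounded in $C_c^\infty$. Fourier transformation gives
\[
\|[\partial_yU^{\mathrm{tr}}(X),O]\|\lesssim R^2\|[X,O]\|
\]
for self-adjoint $X$. By \eqref{eq:YF}, the function $a(t,x)=\|[\phi_\kappa^H(t,x),O]\|$ is bounded at fixed $\kappa$, and
\[
a(t,x)\le a_0(t,x)+CR^2\int_{t'}^t\!\int|(\rho_\kappa\Delta(t,t_1)\rho_\kappa)(x,y)|\,a(t_1,y)\dd y\dd t_1 .
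\]
Here $a_0$ is uniformly bounded. It is supported within $O(1/\kappa)$ of the causal future of $\{t'\}\times\operatorname{supp}(f',g')$.

As a function of $y$, the kernel is supported in a ball of radius $O(t-t_1+1/\kappa)$. Its $L^2$ norm is $\lesssim\log\kappa$, by \eqref{eq:kernels} and the energy estimate for the wave equation. Its $L^1$ norm is therefore $\lesssim(t-t_1+1/\kappa)\log\kappa$. By the inequality of arithmetic and geometric means, the $n$-th iterate of the integral inequality is at most
\[
\frac1{n!}\Big(CR^2\log\kappa\,\Big(\frac1n+\frac1\kappa\Big)\Big)^n .
\]
For $n\ge c\kappa$, with $c>0$ fixed, this is at most $(C_c\kappa^{-2/3}\log\kappa)^n$. For $n<c\kappa$, the iterate is supported within distance $O(c)$ of the causal future above.

Choose $c$ small. Then $a$ is negligible in a neighbourhood of the causal past of $\{t\}\times\operatorname{supp}(f,g)$, between the times $t'$ and $t$. Inserting this in \eqref{eq:YF} and in its time derivative, we see that $[\phi^H(f)+\pi^H(g),O]$ is negligible in norm. The same then holds for $[\W_\kappa(t;f,g),O]$, which proves (c).

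\subsection{Non-triviality}

A family of unitaries which converges weakly to a unitary converges strongly. So it suffices to compute the expectation of the product in (d), in a unit vector $\psi$ lying in a finite sum of clusters. By the uniformity of \eqref{eq:rate}, we may compute it in the regularised theory with
\[
b=\kappa^{(1-\gamma)/4}=\kappa^{23/96}.
\]
By Proposition \ref{prop:energy}, the vector $\U_\kappa(t,t_0)\psi_\kappa$ has $\Q\prec\kappa^{11/12}$. Let $\psi_b$ be its image under $e^{-ib\pi(g)}$, which shifts the field by $bg$. Consider the vectors obtained from $\psi_b$ by at most two operators $e^{ir\pi(f)}$, $|r|\le1$, and by time evolution over an interval of length at most $b^{-3}$. They are all good, so they have $\Q\prec b^4$.

Let $M=\kappa^{1/3}$ and $X=\|\phi_M-bg\|_2^2$. In the vector $\psi_b$ we have $\ev X\prec M+\kappa^{11/24}$. The operators $e^{ir\pi(f)}$ change $\ev X^{1/2}$ by $O(1)$. By \eqref{eq:current}, the time derivative of $\ev X^{1/2}$ is $\prec\kappa^{1/2}$, which is much smaller than $b^3$. Hence, in all these vectors,
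\[
\E\|\rho_\kappa\theta-bg\|_2^2\lesssim\ev X+M+M^{-2}\ev K\prec\kappa^{11/24}.
\]
The Heisenberg derivative of $\pi(f)$ is the multiplication operator $-\phi(Af)-f\cdot\nabla\Vt$. Put $\Theta=\int\lambda(t,x)g^3f\dd x$. Lemma \ref{lem:shift} with $n=3$ gives
\[
\E\big|\phi(Af)+f\cdot\nabla\Vt-b^3\Theta\big|\prec\kappa^{2/3}+\kappa^{11/48}b^2\lesssim\kappa^{-1/96}b^3 .
\]
Now let $z(r)=\ev{e^{i\pi(f)}\psi_b,\U_\kappa(t,t+r)e^{i\pi(f)}\U_\kappa(t+r,t)\psi_b}$, where the second $\pi(f)$ is taken at time $t+r$. Duhamel's formula for the derivative of the exponential, together with the last estimate, gives
\[
\partial_rz=-ib^3\Theta z+o(b^3),\qquad0\le r\le b^{-3}.
\]
Since $z(0)=1$, we obtain $z(b^{-3})\to e^{-i\Theta}$. This proves (d), and with it Theorem \ref{thm:main}. \qed

\section{Conclusions and Outlook}\label{sec:outlook}

We have constructed the $\phi^4$ field, its renormalized Hamiltonians and the generating functional \eqref{eq:Z} on all spatially compact, three-dimensional, globally hyperbolic spacetimes. The construction takes place in real time and places no restriction on the size of the coupling.

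Several properties are not proved here. We work with a fixed foliation and a fixed reference state, and we have not shown that the local algebras are independent of these choices. That would be needed for a locally covariant formulation, and for the passage to non-compact Cauchy surfaces. The time-slice property and the microlocal spectrum condition also remain open.

Finally, our estimates concern bounded observables. They give the existence of $Z_k(j)$, but not the differentiability in $k$ and $j$ which the Wetterich equation requires. A natural route is to iterate the improvement of Section \ref{sec:energy}, so as to obtain moments of the renormalized energy.

\appendix

\section{A technical lemma}\label{app}

The following estimates are of the type used in \cite{BG20}.

\begin{lemma}\label{lem:shift}
Let $\eta$ have law $\mu$, let $\eta_i=T_i\eta$ with $T_i\in\Psi_M$, and let $a$ be bounded in $C^1(\Sigma)$. Let $\theta_i$ be random functions, not necessarily independent of $\eta$. Suppose that $\mathcal N\ge1$ and $\E\|\theta_i\|_{H^1}^2+\E\|\theta_i\|_4^4\le\mathcal N$. Put
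\[
\mathcal R_n=\int a\Big(\wick{\textstyle\prod_{i=1}^n(\eta_i+\theta_i)}-\wick{\prod_{i=1}^n\eta_i}-\prod_{i=1}^n\theta_i\Big)\dd x,
\]
where Wick products are taken with the covariance of the $\eta_i$. Then
\[
\E|\mathcal R_4|\lesssim(M\mathcal N\log\kappa)^{1/2}+\mathcal N^{11/12}\log\kappa,\qquad\E|\mathcal R_3|\lesssim\mathcal N^{2/3}\log\kappa,\qquad\E|\mathcal R_2|\lesssim\mathcal N^{1/2}.
\]
The purely Gaussian terms have mean zero. For $n\le3$ their $L^2$ norms are $\lesssim(M\log\kappa)^{1/2}$.
\end{lemma}

\begin{proof}
The kernels of $A^{-1}$ and $A^{-1/2}$ are $O(1+|\log d|)$ and $O(1/d)$. Wick's theorem, \eqref{eq:kernels} and the equivalence of moments of Gaussian polynomials give
\[
\E\|\wick{\eta_1\eta_2\eta_3}\|_{H^{-1}}^2\lesssim M\log\kappa,\qquad\E\|\wick{\eta_1\eta_2}\|^4_{W^{-1,4}}\lesssim(\log\kappa)^4,\qquad\E\|\eta_1\|^{12}_{W^{-2/3,12}}\lesssim1 .
\]
The statement on the purely Gaussian terms follows from the same covariance bounds.

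We expand $\mathcal R_n$ multilinearly and estimate each term by duality. The Leibniz rule gives
\[
\|\theta_1\theta_2\|_{W^{1,4/3}}\lesssim\|\theta_1\|_4\|\theta_2\|_{H^1}+\|\theta_2\|_4\|\theta_1\|_{H^1}.
\]
Interpolation gives $\|\theta\|_{W^{2/3,12/5}}\lesssim\|\theta\|_{H^1}^{2/3}\|\theta\|_4^{1/3}$. By the fractional Leibniz rule, $\|\theta_1\theta_2\theta_3\|_{W^{2/3,12/11}}$ and $\|\theta_1\theta_2\|_{W^{2/3,3/2}}$ are bounded by sums of products in which one factor has this norm and the others have the $L^4$ norm.

We now apply H\"older's inequality on the probability space. For $n=4$, the terms with one, two and three factors $\theta$ are bounded by constants times $(M\mathcal N\log\kappa)^{1/2}$, $\mathcal N^{3/4}\log\kappa$ and $\mathcal N^{11/12}$. For $n=3$, the terms with one and two factors $\theta$ are bounded by constants times $\mathcal N^{1/2}\log\kappa$ and $\mathcal N^{2/3}$. The case $n=2$ follows by pairing $H^1$ with $H^{-1}$.
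\end{proof}

\begin{thebibliography}{DDPR24}\small

\bibitem[BFR21]{BFR21} D.~Bahns, K.~Fredenhagen, K.~Rejzner, \emph{Local nets of von Neumann algebras in the sine-Gordon model}, Commun. Math. Phys. 383 (2021).

\bibitem[BDFT23]{BDFT23} I.~Bailleul, N.~V.~Dang, L.~Ferdinand, T.~D.~T\^o, \emph{$\Phi^4_3$ measures on compact Riemannian 3-manifolds}, arXiv:2304.10185.

\bibitem[BG20]{BG20} N.~Barashkov, M.~Gubinelli, \emph{A variational method for $\Phi^4_3$}, Duke Math. J. 169 (2020).

\bibitem[BJM23]{BJM23} J.~Barata, C.~J\"akel, J.~Mund, \emph{The $P(\varphi)_2$ model on de Sitter space}, Mem. Amer. Math. Soc. 281 (2023).

\bibitem[BS05]{BS05} A.~Bernal, M.~S\'anchez, \emph{Smoothness of time functions and the metric splitting of globally hyperbolic spacetimes}, Commun. Math. Phys. 257 (2005).

\bibitem[BF00]{BF00} R.~Brunetti, K.~Fredenhagen, \emph{Microlocal analysis and interacting quantum field theories: renormalization on physical backgrounds}, Commun. Math. Phys. 208 (2000).

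\bibitem[BF20]{BF20} D.~Buchholz, K.~Fredenhagen, \emph{A $C^*$-algebraic approach to interacting quantum field theories}, Commun. Math. Phys. 377 (2020).

\bibitem[Cos26]{Cos26} B.~Costeri, \emph{A perturbative approach to the Wetterich equation for Bosonic and Fermionic interacting fields}, arXiv:2605.22436.

\bibitem[DDPR24]{DDPR24} E.~D'Angelo, N.~Drago, N.~Pinamonti, K.~Rejzner, \emph{An algebraic QFT approach to the Wetterich equation on Lorentzian manifolds}, Ann. Henri Poincar\'e 25 (2024), arXiv:2202.07580.

\bibitem[DP23]{DP23} E.~D'Angelo, N.~Pinamonti, \emph{Local solutions of RG flow equations from the Nash-Moser theorem}, arXiv:2310.20596.

\bibitem[Dim84]{Dim84} J.~Dimock, \emph{$P(\varphi)_2$ models with variable coefficients}, Ann. Phys. 154 (1984).

\bibitem[FO76]{FO76} J.~Feldman, K.~Osterwalder, \emph{The Wightman axioms and the mass gap for weakly coupled $(\varphi^4)_3$ quantum field theories}, Ann. Phys. 97 (1976).

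\bibitem[GW14]{GW14} C.~G\'erard, M.~Wrochna, \emph{Construction of Hadamard states by pseudo-differential calculus}, Commun. Math. Phys. 325 (2014).

\bibitem[GW93]{GW93} S.~G\l azek, K.~Wilson, \emph{Renormalization of Hamiltonians}, Phys. Rev. D 48 (1993).

\bibitem[Gli68]{Gli68} J.~Glimm, \emph{Boson fields with the ${:}\Phi^4{:}$ interaction in three dimensions}, Commun. Math. Phys. 10 (1968).

\bibitem[GJ73]{GJ73} J.~Glimm, A.~Jaffe, \emph{Positivity of the $\varphi^4_3$ Hamiltonian}, Fortschr. Phys. 21 (1973).

\bibitem[Gro75]{Gro75} L.~Gross, \emph{Logarithmic Sobolev inequalities}, Amer. J. Math. 97 (1975).

\bibitem[Hir60]{Hir60} J.~Hirschfelder, \emph{Classical and quantum mechanical hypervirial theorems}, J. Chem. Phys. 33 (1960).

\bibitem[HW02]{HW02} S.~Hollands, R.~Wald, \emph{Existence of local covariant time ordered products of quantum fields in curved spacetime}, Commun. Math. Phys. 231 (2002).

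\bibitem[Jun96]{Jun96} W.~Junker, \emph{Hadamard states, adiabatic vacua and the construction of physical states for scalar quantum fields on curved spacetime}, Rev. Math. Phys. 8 (1996); erratum 14 (2002).

\bibitem[LV26]{LV26} R.~Li, B.~Vicedo, \emph{Effective Hamiltonians and Wilson--Polchinski renormalisation}, arXiv:2602.19880.

\bibitem[MS76]{MS76} J.~Magnen, R.~S\'en\'eor, \emph{The infinite volume limit of the $\varphi^4_3$ model}, Ann. Inst. H. Poincar\'e A 24 (1976).

\bibitem[NRSS09]{NRSS09} B.~Nachtergaele, H.~Raz, B.~Schlein, R.~Sims, \emph{Lieb--Robinson bounds for harmonic and anharmonic lattice systems}, Commun. Math. Phys. 286 (2009).

\bibitem[Rej26]{Rej26} K.~Rejzner, \emph{Algebraic Quantum Field Theory}, arXiv:2610.37904.

\bibitem[Sch05]{Sch05} T.~Schlegelmilch, \emph{Local scattering operators for $P(\phi)_2$ models and the time-dependent Schr\"odinger equation}, arXiv:math-ph/0512091.

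\bibitem[Tal96]{Tal96} M.~Talagrand, \emph{Transportation cost for Gaussian and other product measures}, Geom. Funct. Anal. 6 (1996).

\bibitem[Tay81]{Tay81} M.~Taylor, \emph{Pseudodifferential Operators}, Princeton University Press, 1981.

\end{thebibliography}

\end{document}
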